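# Deterministic Minimum Cut with Near-Optimal Rounds, Work, and Cut Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that finds an exact minimum cut of a weighted network in $\tilde O(\sqrt n+D)$ CONGEST rounds, whatever the value of the cut. The same algorithm runs on a PRAM with $\tilde O(m)$ work and polylogarithmic depth. It can also be implemented with $\tilde O(n)$ cut queries, improving the deterministic bound $\tilde O(n^{3/2})$. The bounds on rounds, work and queries are optimal up to polylogarithmic factors, and each of the three results was previously known only with randomization. The main step is a deterministic construction of Karger's tree packing from polylogarithmically many aggregation steps.

## 1. Introduction

Let $G=(V,E,w)$ be an undirected weighted graph with $n$ vertices, $m$ edges, hop diameter $D$ and minimum cut value $\lambda$. The notation $\tilde O$ hides factors $(\log n)^{O(1)}$.

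### Previous results

**Distributed algorithms.** Nanongkai [Nan14] computed $\lambda$ in $\tilde O((\sqrt n+D)\,\mathrm{poly}(\lambda))$ rounds, and Nanongkai and Su [NS14] obtained the dependence $\lambda^4$. These algorithms are deterministic. After [DHNS19, GNT20], Dory, Efron, Mukhopadhyay and Nanongkai [DEMN21] gave a *randomized* exact algorithm with $\tilde O(\sqrt n+D)$ rounds, matching the lower bound of [DHK+12].

Ghaffari and Zuzic [GZ22] derandomized one half of that approach: finding the best cut that crosses a given tree at most twice. The other half, finding the trees, remained randomized. To my knowledge, no deterministic exact algorithm with a sublinear number of rounds was known for general $\lambda$, even when $D$ is small.

**Parallel algorithms.** Karger and Motwani [KM97] put minimum cut in NC, with large polynomial work. Randomized algorithms achieve $\tilde O(m)$ work and polylogarithmic depth [GG18, LMN21]. Deterministic $\tilde O(m)$ time is known sequentially, by Henzinger, Li, Rao and Wang [HLRW24], following [KT19, Li21]. Agarwala and Varma [AV26] note that no efficient deterministic PRAM algorithm is known.

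**Cut queries.** Here an oracle returns the weight of any specified cut, and only oracle calls are counted. Randomized algorithms use $\tilde O(n)$ queries [RSW18, MN20]. For simple graphs, the deterministic bound $\tilde O(n^{5/3})$ [ASW25] was improved to $\tilde O(n^{3/2})$ by Kenneth-Mordoch [Ken26], who poses the deterministic complexity as the main open question. Lee [Lee26] obtained $\tilde O(n^{3/2})$ for arbitrary weights. The known deterministic lower bound is $\Omega(n)$ [LLSZ21].

### New results

**Theorem 1.** *An exact minimum cut can be computed deterministically*

* *(a) in $\tilde O(\sqrt n+D)$ CONGEST rounds, and in $\tilde O(D)$ rounds on networks that exclude a fixed minor;*
* *(b) on a PRAM with $\tilde O(m)$ work and $(\log n)^{O(1)}$ depth;*
* *(c) with $\tilde O(n)$ cut queries.*

*In (a) and (b), $G$ is connected and has positive integer weights at most $n^{O(1)}$. In (c), the weights are arbitrary nonnegative reals.*

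The logarithmic exponents are large, and I have not optimized them.

### Outline and credit

As in Karger's algorithm [Kar00], we look for a few spanning trees such that a minimum cut crosses one of them at most twice. Packing trees is easy once every edge has weight at least $\lambda/\mathrm{polylog}\,n$. The difficulty is to sparsify the lighter edges without random sampling. There are two new ingredients.

1. **Parallel construction of cores (Section 3).** Using only short diffusions, we cover most of the graph by sets that every small cut splits very unevenly. These are versions of the strong clusters of [KT19, HLRW24], whose constructions are sequential. The observation that a side containing no source receives little diffusing mass comes from [KT19].
2. **Bootstrapping with a list of forests (Sections 5 and 6).** If small cuts cross a list of forests rarely on average, we can sparsify most light edges. The sparsified graph then lets us extend every forest by a Borůvka step. The quality of the sparsification depends on the average crossing number and *not on the length of the list*, so no loss compounds from step to step.

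Two further ideas come from Li [Li21]: controlling an unbalanced cut through pairs of low-degree pieces, and protecting the other cuts by adding a light auxiliary graph (see also [Lee26]). Section 4 adapts the small-step, pairwise-independent walk of Ghaffari, Grunau and Rozhoň [GGR23]. Sparsifying by repeated bounded reweighting is in the spirit of [RR20].

## 2. Preliminaries

Write $\partial S$ for the set of edges with exactly one endpoint in $S$. For an edge vector $y$, write $y(E')=\sum_{e\in E'}y_e$. A cut $S$ *2-respects* a tree $T$ if $|T\cap\partial S|\le2$. All forests contain every vertex.

We fix $\varepsilon=1/100$. We may take $n$ to be an upper bound on the number of vertices that exceeds a large constant. Vertices and edges have $O(\log n)$-bit IDs. "Polylog" means at most $(\log n)^{O(1)}$.

Let every vertex and edge store polylog bits. An algorithm is **fast** if it is deterministic and consists of polylog many steps of the following kinds.

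* **(P1)** Edges read the states of their endpoints, and vertices and edges compute locally for polylog time.
* **(P2)** Each vertex obtains the sum or minimum of values on its incident edges.
* **(P3)** Given a subgraph, each vertex obtains the sum or minimum of vertex values over its component.
* **(P4)** Given a forest, its trees are rooted and subtree sums are computed.

Minimum spanning trees can be found fast by Borůvka's algorithm. By (P3), a fast algorithm can be run on a graph obtained by contracting connected vertex sets. It can also be run on disjoint connected subgraphs simultaneously.

We use two known facts.

**Fact A.** Each of (P1)–(P4) takes polylog deterministic rounds in the Minor-Aggregation model [GZ22]. Hence each takes $\tilde O(\sqrt n+D)$ deterministic CONGEST rounds, and $\tilde O(D)$ on excluded-minor networks [GZ22, Theorem 17]. On a PRAM, each takes $\tilde O(m)$ work and polylog depth deterministically, by sorting, connectivity [SV82] and Euler tours [TV85].

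**Fact B.** Given a spanning tree $T$, a lightest cut that 2-respects $T$ can be found deterministically

* in polylog Minor-Aggregation rounds, and so within the CONGEST bounds above [GZ22, Theorem 40];
* with $\tilde O(m)$ work and polylog depth [LMN21];
* with $O(n\log n)$ cut queries, for nonnegative real weights, even if $T$ contains non-edges of $G$ ([Lee26], adapting [MN20, GMW21]).

Our main task is to prove the following.

**Theorem 2.** *Let $G$ be connected, with $w_e\ge1/U$ for all $e$ and $w(E)\le U$, where $3\le U\le n^{O(1)}$. A fast algorithm outputs polylog many spanning trees of $G$. If $\lambda\ge1$, then every cut of weight at most $4/3$ 2-respects one of them.*

For the running time, weights are dyadic rationals of polylog length. The correctness proofs hold for real weights.

**Proof of Theorem 1(a,b) from Theorem 2.** Try the $O(\log n)$ scale factors $s=a2^{-j}$ with $a\in\{4,5,6,7\}$ and $0\le j\le O(\log n)$. Consecutive factors have ratio at most $5/4$, so one of them satisfies $1\le s\lambda\le5/4$. For each $s$, apply Theorem 2 to $sw$. Apply Fact B with the original weights to every resulting tree, and return the best cut. Fact A gives the bounds. ∎

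## 3. Cores

**Lemma 3.** *Consider a graph with nonnegative weights $w$ and integer masses $d(v)\ge\max\{1,2\deg_w(v)\}$, where $d(V)\le n^{O(1)}$. Let $k\ge1$ and $1/\phi\ge1$ be polylog. A fast algorithm finds disjoint vertex sets, called cores, such that:*

1. *The edges that do not lie inside a core have total weight at most $\phi\,d(V)$.*
2. *Every $S$ with $w(\partial S)\le k$ satisfies*
$$\sum_{\text{cores }\Gamma}\min\{d(\Gamma\cap S),\,d(\Gamma\setminus S)\}\le K,\qquad\text{where }K=k\,(\phi^{-1}\log n)^{O(1)}.$$

The rest of this section proves the lemma. Fix an integer $H=O(\log n)$ with $H\ge1+\log_2d(V)$, and set
$$\sigma=\frac1{8H},\quad \gamma=\frac{\phi}{50H^2},\quad \psi=\frac{\phi}{2H},\quad \frac1\zeta=\Big\lceil\frac1{\psi\gamma}\Big\rceil,\quad t=\frac H{\zeta^2},\quad b=\Big\lceil\frac{13tk}{\sigma^3}\Big\rceil,\quad \beta=\frac\gamma{4b}.$$
All these numbers and their reciprocals are polylog, and $1/b\le\gamma$.

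We maintain a partition into connected clusters. Let $C$ be a cluster and $M=d(C)$. Call $R\subseteq C$ a **split** if
$$\min\{d(R),\,d(C\setminus R)\}\ge\max\{\beta M,\ w(R,C\setminus R)/\psi\}.$$
We show how to find either a split or a core of $C$.

### 3.1 Diffusion

For distinct $v,v'\in C$ let $P(v,v')=w(v,v')/d(v)$, and choose $P(v,v)\ge1/2$ to make $P$ stochastic. Put $\bar P=\frac1t\sum_{s=0}^{t-1}P^s$.

Give each vertex $v$ exactly $d(v)$ *tokens*, and order the $M$ tokens by vertex ID. Identify a vertex set with the set of its tokens. Let $\pi$ be the uniform distribution on tokens, and let $\mathbb E$ be expectation under $\pi$.

For tokens $i,i'$ at vertices $v,v'$, put $A(i,i')=\bar P(v,v')/d(v')$. By reversibility, $A$ is symmetric and doubly stochastic. Write $A(X,Y)$ for the sum of its entries over $X\times Y$. For a nonempty token set $X$, define
$$f_X(i)=\frac{M}{|X|}A(X,i),\qquad \operatorname{err}(X)=\mathbb E(1-f_X)_+=1-\mathbb E\min\{f_X,1\}.$$
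The function $f_X$ has mean 1 and depends only on the vertex holding $i$. For a vertex function $f$, let $\operatorname{TV}(f)=\sum w_{vv'}|f(v)-f(v')|$, summed over the edges inside $C$.

We need two standard estimates. The first is that, for every vertex set $S\subseteq C$,
$$A(S,C\setminus S)\le t\,w(S,C\setminus S).\tag{1}$$
Indeed, each step of the stationary walk goes from $S$ to $C\setminus S$ with probability $w(S,C\setminus S)/M$, and we take a union bound over the steps.

The second is
$$\operatorname{TV}(f_X)\le\zeta M.\tag{2}$$
To prove it, let $f\ge0$ have mean 1, and put $\operatorname{Ent}f=\mathbb E[f\ln f]$. Consider the two distributions $\pi(v)P(v,v')f(v')$ and $\pi(v)P(v,v')(Pf)(v)$ on pairs $(v,v')$. The relative entropy of the first with respect to the second is $\operatorname{Ent}f-\operatorname{Ent}Pf$. The triangle inequality with $P(v,v)\ge1/2$, followed by Pinsker's inequality, gives
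$$\frac{2\operatorname{TV}(f)}M\le\sum_{v,v'}\pi(v)P(v,v')\,|f(v')-(Pf)(v)|\le\sqrt{2(\operatorname{Ent}f-\operatorname{Ent}Pf)}.$$
Now $f_X=\bar Pf$ for a function $f$ of mean 1 with $0\le f\le M$. Apply the inequality to $f,Pf,\dots,P^{t-1}f$. The entropy drops sum to at most $\ln M$. Convexity of TV and Cauchy–Schwarz give $\operatorname{TV}(f_X)\le M\sqrt{\ln M/(2t)}\le\zeta M$.

### 3.2 Finding a split or a chain of source sets

If $M<4b$, put $J=0$ and $q=M$. Otherwise choose $J\ge1$ with $b\le M/2^{J+1}<2b$, and put $q=2\lfloor M/2^{J+1}\rfloor$. In both cases $q<4b$ and $J+1\le H$. If $J\ge1$, then $q$ is even and $q\ge2b$.

We construct token intervals $X_0\supset\dots\supset X_J$ with $|X_j|=q2^{J-j}$. Each $X_j$ is divided into $q$ equal subintervals, its **classes**. The classes of $X_J$ are single tokens. We write $\operatorname{avg}_Z$ for the average over the classes $Z$ of the interval under discussion, so $f_{X_j}=\operatorname{avg}_Zf_Z$.

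Let $X_0$ consist of the first $q2^J$ tokens. It omits at most a $1/b$ fraction of all tokens. Since $\min\{f_{X_0},1\}\ge A(X_0,\cdot)$, we have $\operatorname{err}(X_0)\le1/b\le\gamma$.

For $j=0,\dots,J$, do the following.

1. For each class $Z$ of $X_j$, compute a vertex function $g_Z$ with values in $\{0,\zeta,2\zeta,\dots,q\}$ such that
$$\min\{f_Z,q\}-2\zeta\le g_Z\le\min\{f_Z,q\}.$$
2. If some level set $\{g_Z\ge r\zeta\}$ with $1\le r\le q/\zeta$ is a split, return it and stop.
3. If $j<J$, let $X_{j+1}$ be the left or right half of $X_j$, chosen so that its error is within $\gamma$ of the smaller of the two errors.

**Claim 3.1.** *If no split is found, then for every $j$,*
$$\operatorname{err}(X_j)\le\operatorname{avg}_Z\operatorname{err}(Z)\le\xi:=5H\gamma.$$

*Proof.* The first inequality is convexity. Fix a class $Z$, and write $g=g_Z$, $R_r=\{g\ge r\zeta\}$ and $p_r=\pi(R_r)$. The edges inside $C$ weigh at most $M/4$, so (2) gives
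$$\zeta\sum_r w(R_r,C\setminus R_r)=\operatorname{TV}(g)\le2\zeta M.$$
We have $g=\zeta\sum_r\mathbf 1_{R_r}$, and no $R_r$ is a split. Therefore
$$\mathbb E(\mathbb Eg-g)_+\le\zeta\sum_rp_r(1-p_r)\le\zeta\sum_r\Big(\beta+\frac{w(R_r,C\setminus R_r)}{\psi M}\Big)\le q\beta+\frac{2\zeta}\psi\le3\gamma.$$
Since $g\le f_Z$ and $\mathbb Eg\le1$,
$$\mathbb E\min\{f_Z,1\}\ge\mathbb E\min\{g,\mathbb Eg\}\ge\mathbb Eg-3\gamma\ge\mathbb E\min\{f_Z,q\}-4\gamma.$$
Pointwise, $\operatorname{avg}_Z\min\{f_Z,q\}\ge\min\{f_{X_j},1\}$: either no term is truncated, or one term alone contributes 1. Hence
$$\operatorname{avg}_Z\operatorname{err}(Z)\le\operatorname{err}(X_j)+4\gamma.$$
Each half of $X_j$ is a union of classes, so convexity gives $\operatorname{err}(X_{j+1})\le\operatorname{avg}_Z\operatorname{err}(Z)+\gamma$. By induction, the average error at level $j$ is at most $5\gamma(j+1)\le\xi$. ∎

### 3.3 From the chain to a core

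Suppose no split was found. For $j=J,J-1,\dots,0$ we define retained sources $Y_j\subseteq X_j$ and vertex sets $\Gamma_j$. Once $Y_j$ is defined, put
$$f'_Z(i)=\frac M{|Z|}A(Z\cap Y_j,i),\qquad a_j=\operatorname{avg}_Z\min\{f'_Z,1\},$$
where $Z$ ranges over the classes of $X_j$.

Start with $Y_J=X_J$ and a vertex set $\Gamma_J$ satisfying $\{a_J\ge4/5\}\subseteq\Gamma_J\subseteq\{a_J\ge3/4\}$. For $j<J$, choose in turn a vertex set $\Omega_j$, the set $Y_j$, and a vertex set $\Gamma_j$, such that
$$\begin{aligned}
\Gamma_{j+1}\cap\{f_{X_j}\le2\}&\subseteq\Omega_j\subseteq\Gamma_{j+1}\cap\{f_{X_j}\le3\},\\
\{i\in X_j:A(i,\Omega_j)\ge2\sigma\}&\subseteq Y_j\subseteq\{i\in X_j:A(i,\Omega_j)\ge\sigma\},\\
\{a_j\ge2\sigma\}&\subseteq\Gamma_j\subseteq\{a_j\ge\sigma\}.
\end{aligned}$$
The slack lets each vertex decide membership from approximate values. **The core of $C$ is $\Gamma_0$.**

**Claim 3.2.** $d(C\setminus\Gamma_0)\le\phi M$.

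*Proof.* Let $\mu_j=1-\pi(\Gamma_j)$. Claim 3.1 and Markov's inequality give $\mu_J\le5\xi$.

Let $j<J$. Since $\mathbb E(f_{X_j}-1)_+=\operatorname{err}(X_j)\le\xi$, we have $\pi(\Omega_j)\ge1-\mu_{j+1}-\xi$. Thus
$$A(X_j,\Omega_j)/|X_j|=\mathbb E[f_{X_j}\mathbf 1_{\Omega_j}]\ge1-\mu_{j+1}-2\xi.$$
Every token of $X_j\setminus Y_j$ sends more than $1-2\sigma$ of its mass outside $\Omega_j$. Hence
$$\frac{|X_j\setminus Y_j|}{|X_j|}\le\frac{\mu_{j+1}+2\xi}{1-2\sigma}.$$
Moreover $\mathbb E(1-a_j)\le\xi+|X_j\setminus Y_j|/|X_j|$, and $1-a_j>1-2\sigma$ outside $\Gamma_j$. Therefore
$$\mu_j\le\frac{\mu_{j+1}+3\xi}{(1-2\sigma)^2}.$$
As $(1-2\sigma)^{2H}\ge1/2$, we get $\mu_0\le2(5+3J)\xi\le10H\xi=\phi$. ∎

The next claim is the key point. A side of a small cut that contains few sources misses most classes *entirely*. It then receives very little mass from those classes, which resets the bound at every level.

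**Claim 3.3.** *If $S\subseteq C$ and $\kappa:=w(S,C\setminus S)\le k$, then*
$$\min\{d(\Gamma_0\cap S),\,d(\Gamma_0\setminus S)\}\le4t\kappa/\sigma.$$

*Proof.* Replacing $S$ by $C\setminus S$ if needed, assume that $S$ contains at most half of $X_J$. We prove by downward induction that
$$\pi(S\cap\Gamma_j)\le\frac{2t\kappa}{\sigma|X_j|}.\tag{3}$$
Call a class $Z$ of $X_j$ *clean* if $Z\cap Y_j\cap S=\emptyset$. It suffices to show that
$$\frac1q\sum_{Z\text{ clean}}f'_Z(i)\ge\frac\sigma2\qquad\text{for all }i\in\Gamma_j.\tag{4}$$
Indeed, summing (4) over $i\in S\cap\Gamma_j$ and using (1) gives
$$\frac\sigma2\,\pi(S\cap\Gamma_j)\le\frac1{|X_j|}\sum_{Z\text{ clean}}A(Z\cap Y_j,S)\le\frac{A(C\setminus S,S)}{|X_j|}\le\frac{t\kappa}{|X_j|}.$$

The left side of (4) is at least $a_j(i)$ minus the fraction of unclean classes. For $j=J$ the classes are single tokens, so this is at least $3/4-1/2\ge\sigma/2$.

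For $j<J$, use the definitions of $Y_j$ and $\Omega_j$, inequality (1), and (3) at level $j+1$:
$$\begin{aligned}
\sigma|S\cap Y_j|&\le A(S\cap Y_j,\Omega_j)\le A(S,C\setminus S)+A(X_j,S\cap\Omega_j)\\
&\le t\kappa+3|X_j|\,\pi(S\cap\Gamma_{j+1})\le t\kappa+12t\kappa/\sigma.
\end{aligned}$$
So $|S\cap Y_j|\le13tk/\sigma^2\le\sigma b\le\sigma q/2$. Thus at most a $\sigma/2$ fraction of the classes are unclean, and (4) follows from $a_j\ge\sigma$ on $\Gamma_j$.

Finally, apply (3) with $j=0$ and $|X_0|\ge M/2$. ∎

### 3.4 Proof of Lemma 3

Start with the connected components as clusters, and process all clusters simultaneously. When a cluster yields a split, replace it by the connected components of the two sides. Otherwise output its core and retire the cluster.

A split shrinks masses by a factor of at most $1-\beta$, so there are $O(H/\beta)$ generations. Charge the edges of each split to the tokens on its smaller side. A token is charged at most $H$ times, and at most $\psi$ each time. So the split edges weigh at most $\phi\,d(V)/2$.

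By Claim 3.2 and $\deg_w\le d/2$, the edges touching non-core vertices also weigh at most $\phi\,d(V)/2$. This proves part 1. Summing Claim 3.3 over the final clusters proves part 2, with $K=4tk/\sigma$.

It remains to check that the algorithm is fast. Tokens are never stored. The endpoints of a token interval are located by binary search on vertex IDs using (P3), after which each vertex knows how many of its tokens lie in the interval. Each function $f_X$, $f'_Z$ or $A(\cdot,\Omega_j)$ takes $t$ applications of $P$, each done by (P1) and (P2). Since $P$ is stochastic, rounding errors only add, so $O(\log n)$ bits of precision suffice. Everything else amounts to polylog many sums over clusters. ∎

## 4. Balancing linear tests

We use a standard family of almost pairwise independent signs (cf. [NN93]).

**Lemma 4.** *If $1/\nu$ is polylog, there is an explicit family $\mathcal H_\nu$ of polylog many functions $\chi$ from IDs to $\{\pm1\}$ such that, for uniform $\chi\in\mathcal H_\nu$,*
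$$\mathbb E\chi(i)=0,\qquad 0\le\mathbb E\chi(i)\chi(j)\le\nu\quad(i\ne j).$$

*Proof.* Let IDs have $\ell$ bits. Choose $p$ among the first $\lceil\ell/\nu\rceil$ primes, a bit $c$, and a bit vector $a$ as long as the binary expansion of the largest of these primes. Put $\chi(i)=(-1)^{c+\langle a,\,i\bmod p\rangle}$, with $i\bmod p$ written in binary. The bit $c$ makes the mean zero. Also $\mathbb E\chi(i)\chi(j)=\Pr[p\mid i-j]\le\nu$. ∎

A **test** on an edge set $E'$ is a vector $a\in\{-1,0,1\}^{E'}$. Given weights $y$, its *size* is $\sum_e|a_e|y_e$, and its *value at $x$* is $a[x]=\sum_ea_ey_ex_e$.

**Lemma 5.** *Let $B\ge1$ and $1/\tau\ge1$ be polylog, and put $\alpha=\ln(8n^3)/\tau$. Suppose $0\le y_e\le1/(16\alpha^2B)$ on $E'$, and $y(E')>0$. Consider at most $n^3$ tests of size at most $B$. Suppose their values can all be evaluated fast, each at a designated vertex. Then a fast algorithm finds $x\in[-1,1]^{E'}$ with*
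$$|a[x]|\le\tau\ \text{ for every test }a,\qquad \sum_ey_ex_e^2\ge y(E')/2.$$

*Proof.* Let $1/\delta$ be the power of two in $[\alpha B,2\alpha B)$, and let $\nu=1/(16\alpha^2B^2)$. Start at $x=0$. A step chooses $\chi\in\mathcal H_\nu$ and adds $\delta\chi(e)$ to every coordinate with $|x_e|<1$. The coordinates remain multiples of $\delta$ in $[-1,1]$. After $i$ steps, define
$$\Phi_i=n^{-3}\sum_a\cosh(\alpha\,a[x])+(1-\delta^2)^{-i}\,\frac{\sum_ey_e(1-x_e^2)}{y(E')}.$$
Thus $\Phi_0\le2$.

Consider a step with uniformly random $\chi$. The change $\Delta$ in $\alpha\,a[x]$ satisfies $|\Delta|\le1$, $\mathbb E\Delta=0$ and
$$\mathbb E\Delta^2\le\alpha^2\delta^2\big(B\max_ey_e+\nu B^2\big)\le\delta^2/8.$$
Since $\exp(\pm\Delta)\le1\pm\Delta+\Delta^2$, each cosh term grows in expectation by a factor of at most $1+\delta^2/8$. For a moving coordinate, the expected new value of $1-x_e^2$ is $1-x_e^2-\delta^2\le(1-\delta^2)(1-x_e^2)$. For the other coordinates it stays zero. Hence $\mathbb E\Phi_{i+1}\le(1+\delta^2/8)\Phi_i$.

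The algorithm tries every $\chi$ and takes one that minimizes $\Phi_{i+1}$ to within $\delta^2/6$. After $3/\delta^2$ steps, the potential is at most $\exp(3/8)(2+1/2)<4$. The first term then gives $\alpha|a[x]|\le\ln(8n^3)$ for every test. The second gives $\sum_ey_e(1-x_e^2)\le4\exp(-3)\,y(E')\le y(E')/2$. ∎

## 5. Sparsifying with the help of forests

First we use a forest to group the vertices into few blocks. The construction is the critical-vertex decomposition from parallel tree contraction [GMT88].

**Lemma 6.** *Let $F\subseteq E$ be a forest with at most $N$ components. Let $y\ge0$ be weights on $E$ with total $W$, and let $\theta>0$. A fast algorithm partitions $V$ into at most $N+4W/\theta$ blocks, each connected in $F$, with the following property. For every $S\subseteq V$ there is a union of blocks $\bar S$ such that*
$$y(\partial S\,\triangle\,\partial\bar S)\le\theta\,|F\cap\partial S|.$$

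*Proof.* Root $F$. Let $s(v)$ be the sum of the $y$-degrees in the subtree of $v$, divided by $\theta$. Call $v$ *critical* if $\lfloor s(v)\rfloor$ is positive and exceeds $\lfloor s(v')\rfloor$ for every child $v'$.

The subtree of $v$ contains at most $\max\{0,2\lfloor s(v)\rfloor-1\}$ critical vertices. This follows by induction, distinguishing whether $v$ has zero, one, or at least two children with $s\ge1$. So there are at most $4W/\theta$ critical vertices in total.

Mark the critical vertices and the roots. Assign each vertex to the block of its nearest marked ancestor, possibly itself.

For an unmarked vertex $v$, the part of its subtree lying in its own block has total $y$-degree below $\theta$. This is clear if $s(v)<1$. Otherwise, following children with the same value of $\lfloor s\rfloor$ leads to a critical descendant $v'$. The part in question avoids the subtree of $v'$, and $s(v)-s(v')<1$.

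Let $\bar S$ be the union of the blocks whose marked vertex is in $S$. Each vertex of $S\triangle\bar S$ lies below an edge of $F\cap\partial S$ within its own block. So $S\triangle\bar S$ has total $y$-degree at most $\theta|F\cap\partial S|$. Every edge of $\partial S\triangle\partial\bar S$ touches this set. ∎

Let $\mathcal F$ be a list of polylog many forests of $G$, each with at most $N$ components. Call a vertex set $S$ **$k$-protected** if

* $\operatorname{avg}_{F\in\mathcal F}|F\cap\partial S|\le k$, or
* $S$ is a component of some forest in $\mathcal F$.

**Lemma 7.** *Let $k\ge1$ and $1/\eta\ge1/\varepsilon$ be polylog. There is $u\le1/16$, with $1/u$ a polylog integer that does not depend on $\mathcal F$, its length, or $N$, for which the following holds. Given weights $0\le y_e\le u$ with total $W\ge\varepsilon N$, a fast algorithm finds $x\in[-1,1]^E$ such that*

1. $\sum_ey_ex_e^2\ge W/4$;
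2. $\big|\sum_{e\in\partial S}y_ex_e\big|\le6\eta$ *for every $k$-protected $S$ with $y(\partial S)\le2$.*

*Proof.* **Blocks and cores.** Put $1/\theta=\lceil k/\eta^2\rceil$. For each $F\in\mathcal F$, contract the blocks given by Lemma 6 and give the resulting graph the weights $y/\theta$. Give each block $X$ the mass
$$d(X)=\max\{1,\lceil2y(\partial X)/\theta\rceil\}.$$
The total mass is at most $N+8W/\theta\le9W/\theta\le n^3$. Apply Lemma 3 with cut bound $3/\theta$ and $\phi=\eta/18$. The resulting bound $K\ge2$ depends only on $n$, $k$ and $\eta$.

Call an edge *exposed for $F$* if it joins two distinct blocks that are not in a common core. These edges have $y$-weight at most $\theta\phi\cdot9W/\theta=\eta W/2$. Let $E'$ consist of the edges that are exposed for at most an $\eta$ fraction of the list. By Markov's inequality, $y(E')\ge W/2$. We set $x=0$ outside $E'$.

**Tests.** Put $\tau=\eta/(3K^2)$ and $\nu=\tau/K$. Fix $F$. For distinct blocks $X,X'$ in a common core, let $z(X,X')$ be the sum of $y_ex_e$ over the edges between them. For all other pairs put $z(X,X')=0$. For every $F\in\mathcal F$ we impose the following tests:

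* $\sum_{X'}\chi(X')\,z(X,X')$, for every block $X$ with $d(X)\le K$, and for every $\chi\in\mathcal H_\nu$ as well as $\chi\equiv1$. A block uses the ID of its marked vertex.
* $\sum_{e\in\partial S}y_ex_e$, for every component $S$ of $F$ with $y(\partial S)\le2$.

There are $\tilde O(n)\le n^3$ tests, each of size at most $K$. For fixed $F$ and $\chi$, the tests are sums over the edges leaving disjoint connected sets, so they can be evaluated fast.

Apply Lemma 5 on $E'$ with $B=K$, taking $1/u=\lceil16\alpha^2K\rceil$. This $u$ depends only on $n$, $k$ and $\eta$. We obtain part 1, and also part 2 for the components of the forests.

**Pairs of blocks.** Let $d(X)\le K$. Multiply the test for $(X,\chi)$ by $\chi(X')$ and average over $\mathcal H_\nu$. The result has absolute value at most $\tau$. By Lemma 4 it differs from $z(X,X')$ by at most $\nu K=\tau$. Thus
$$|z(X,X')|\le2\tau\qquad\text{for every }X'.\tag{5}$$

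**One good forest.** Suppose now that $y(\partial S)\le2$ and $\operatorname{avg}_F|F\cap\partial S|\le k$. Call $F$ *good* if $|F\cap\partial S|\le k/\eta$. At most an $\eta$ fraction of the forests are not good.

For a good $F$, Lemma 6 gives $\bar S$ with $y(\partial S\triangle\partial\bar S)\le\eta$. So $\bar S$ has cut weight at most $3/\theta$ in the contracted graph. In each core, take the side of $\bar S$ with smaller mass, and let $\mathcal X$ be the set of all blocks taken. Lemma 3 gives $d(\mathcal X)\le K$. In particular $|\mathcal X|\le K$, and every block in $\mathcal X$ has been tested.

The sum of $y_ex_e$ over the unexposed edges of $\partial\bar S$ equals
$$\sum_{X\in\mathcal X}\Big(\sum_{X'}z(X,X')-\sum_{X'\in\mathcal X}z(X,X')\Big).$$
By the tests with $\chi\equiv1$ and by (5), its absolute value is at most $K\tau+2K^2\tau\le\eta$. Hence the sum over the unexposed edges of $\partial S$ has absolute value at most $2\eta$.

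**Averaging over the list.** For each $F$, split $\sum_{e\in\partial S}y_ex_e$ into its unexposed and exposed parts, and average over $F$. In absolute value:

* The unexposed parts for good forests contribute at most $2\eta$.
* The unexposed parts for the other forests contribute at most $\eta\,y(\partial S)\le2\eta$.
* The exposed parts contribute at most $\eta\,y(\partial S)\le2\eta$, because $x$ is supported on $E'$.

The total is at most $6\eta$. ∎

Iterating this step makes almost all remaining weight lie on heavy edges.

**Lemma 8.** *Let $w$ and $U$ be as in Theorem 2, and let $k\ge1$ be polylog. There is $u$, with $1/u$ a polylog integer that depends only on $n$, $U$ and $k$, for which the following holds. Given $\mathcal F$ and $N$, a fast algorithm finds edge weights $h,y\ge0$ such that:*

1. *Every nonzero $h_e$ is at least $u$, and $y(E)<\varepsilon N$.*
2. *Every $k$-protected $S$ has $(h+y)(\partial S)\ge\min\{1,w(\partial S)\}-\varepsilon$.*
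3. *Every $k$-protected $S$ with $w(\partial S)\le4/3$ has $(h+y)(\partial S)\le4/3+\varepsilon$.*

*Proof.* Put $\Lambda=\ln(U^2/\varepsilon)$, $I=\lceil100\Lambda^2\rceil$ and $\eta=\varepsilon/(6I)$. Take $u$ from Lemma 7. Write $\rho_e=y_e/w_e$, and define
$$\Psi(y)=\sum_ey_e\ln(U/\rho_e),$$
where terms with $y_e=0$ are zero. Start with $y=w$ and $h=0$, and repeat:

* **(i)** For every edge with $y_e\ge u$, set $h_e\leftarrow y_e$ and $y_e\leftarrow0$.
* **(ii)** If $W:=y(E)<\varepsilon N$, stop.
* **(iii)** Compute $x$ by Lemma 7. Replace $y$ by whichever of the two vectors $y^\pm_e=y_e(1\pm x_e/2)$ has the smaller potential $\Psi$, up to an error of $W/1200$.

**Number of iterations.** We always have $\rho_e\le U/3$. Initially $\rho_e=1$, and after step (iii) we have $y_e\le3u/2$ while $w_e\ge1/U$. Hence $y(E)\le\Psi$.

At the start of step (iii), the terms with $\rho_e\ge\varepsilon/U$ contribute at most $\Lambda W$ to $\Psi$. The function $\rho\ln(U/\rho)$ increases on $(0,U/3]$, so the other terms contribute at most $w(E)(\varepsilon/U)\Lambda\le\varepsilon\Lambda\le\Lambda W$. Thus $\Psi\le2\Lambda W$.

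The function $g(r)=r\ln r$ has $g''\ge2/3$ on $[1/2,3/2]$. Therefore
$$\frac{\Psi(y^+)+\Psi(y^-)}2=\Psi(y)-\sum_ey_e\,\frac{g(1+x_e/2)+g(1-x_e/2)}2\le\Psi(y)-\frac1{12}\sum_ey_ex_e^2\le\Psi(y)-\frac W{48}.$$
So step (iii) decreases $\Psi$ by at least $W/50\ge\Psi/(100\Lambda)$. Step (i) does not increase $\Psi$.

Initially $\Psi=w(E)\ln U<U^2$. After $I$ executions of step (iii) we would have $y(E)\le\Psi<\varepsilon$. So there are at most $I$ executions. Each $\rho_e$ stays a dyadic rational of polylog length, and the algorithm is fast.

**Cut values.** Part 1 is immediate. Let $S$ be $k$-protected. Step (i) does not change $(h+y)(\partial S)$. If $y(\partial S)\le2$, step (iii) changes it by at most $6\eta$. If $y(\partial S)>2$, it is at least 1 after the step, because no weight drops by more than half. Since $6\eta I=\varepsilon$, part 2 follows by induction. For the sets in part 3, induction shows that the first case always applies. ∎

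## 6. Growing the trees

The last tool is the usual multiplicative-weights packing argument [PST95, You95].

**Lemma 9.** *Let $c$ be edge capacities with $c_e\ge u$ on their support, and let $L\ge\ln(n^2)/(\varepsilon^2u)$. Choose subsets $A_1,\dots,A_L$ of the support in order. When choosing $A_i$, give edge $e$ the price*
$$p_e=c_e^{-1}(1+\varepsilon u/c_e)^{\ell_e},$$
*where $\ell_e$ counts the earlier sets containing $e$. Suppose every choice satisfies $p(A_i)\le\kappa\sum_ep_ec_e$. Then each edge $e$ lies in at most a $(1+\varepsilon)(\kappa+\varepsilon)c_e$ fraction of the sets.*

*Proof.* The sum $\sum_ep_ec_e$ starts at no more than $n^2$. Choosing $A_i$ adds $\varepsilon u\,p(A_i)$ to it, and so multiplies it by at most $1+\varepsilon u\kappa$. At the end, therefore,
$$\ell_e\ln(1+\varepsilon u/c_e)\le\ln(n^2)+L\varepsilon u\kappa\le L\varepsilon u(\kappa+\varepsilon).$$
Now use $\ln(1+a)\ge a/(1+\varepsilon)$ for $0\le a\le\varepsilon$. ∎

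### Proof of Theorem 2

Assume $\lambda\ge1$, and call a cut *small* if its weight is at most $4/3$. Fix the parameters in the following order:

1. $r=\lceil\log_{3/2}n\rceil$ and $k=6r/\varepsilon$;
2. $u$ is the smaller of $1/k$ and the value given by Lemma 8 for this $k$;
3. $L=\lceil\ln(n^2)/(\varepsilon^2u)\rceil$.

We will use lists of length $L$. This is not circular, because $u$ does not depend on the length of the list.

**Stage 1: trees with $O(\log n)$ crossings on average.** We maintain forests $F_1,\dots,F_L$, initially edgeless. After $j$ phases, the following invariant holds:

* Each forest has at most $\max\{1,(2/3)^jn\}$ components.
* Every small cut $S$ has $\operatorname{avg}_i|F_i\cap\partial S|\le6j$.

Let $j<r$ and $N=(2/3)^jn>1$. Apply Lemma 8 to the current list, obtaining $h$ and $y$. Small cuts are $k$-protected, so each has $h(\partial S)\le4/3+\varepsilon$.

Process $i=1,\dots,L$ in order, using the prices of Lemma 9 with $c=h$. Every component $X$ of $F_i$ with $h(\partial X)\ge1/2$ selects its cheapest outgoing edge in the support of $h$, breaking ties by edge ID. Let $A_i$ be the set of selected edges, and add it to $F_i$. As in Borůvka's algorithm, this creates no cycle.

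The edge selected by $X$ has price at most $2\sum_{e\in\partial X}p_eh_e$. Hence $p(A_i)\le4\sum_ep_eh_e$. By Lemma 9, the average crossing number of a small cut grows by at most
$$(1+\varepsilon)(4+\varepsilon)(4/3+\varepsilon)<6.$$

Next consider a forest $F_i$ that was not already a tree. Its components are $k$-protected and have $w(\partial X)\ge1$. So a component that selects no edge has $y(\partial X)>1/2-\varepsilon>1/4$. Since $y(E)<\varepsilon N$, there are at most $8\varepsilon N$ such components. Every other component merges with at least one more. At most $8\varepsilon N+N/2\le2N/3$ components remain.

This proves the invariant. After $r$ phases all the forests are spanning trees, and every small cut crosses one of them at most $6r=\varepsilon k$ times.

**Stage 2: two crossings.** For each tree $T$ from Stage 1, apply Lemma 8 to the one-element list $(T)$ with $N=1$. Put
$$c=h+\tfrac1k\mathbf 1_T.$$
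All nonzero capacities are at least $u$.

Every cut has capacity at least $1-2\varepsilon$. If it crosses $T$ more than $k$ times, the second term alone ensures this. Otherwise the cut is $k$-protected, and parts 1 and 2 of Lemma 8 apply. On the other hand, a small cut that crosses $T$ at most $\varepsilon k$ times has capacity at most $4/3+2\varepsilon$.

Apply Lemma 9 to $c$, taking $A_i$ to be a minimum spanning tree of the support of $c$ under the current prices. To bound its price, let $s\ge0$ and suppose that the edges of price at most $s$ form $n_s$ components. The tree has exactly $n_s-1$ edges of price above $s$. If $n_s\ge2$, summing the capacities of the components' cuts gives
$$c(\{e:p_e>s\})\ge(1-2\varepsilon)\,n_s/2.$$
Integrating over $s$ shows that $p(A_i)\le\frac2{1-2\varepsilon}\sum_ep_ec_e$.

Consequently, a small cut that crosses $T$ at most $\varepsilon k$ times crosses $A_1,\dots,A_L$ on average at most
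$$(1+\varepsilon)\Big(\frac2{1-2\varepsilon}+\varepsilon\Big)\Big(\frac43+2\varepsilon\Big)<2.81$$
times. It therefore 2-respects one of them.

Output all $L^2$ trees from Stage 2. The algorithm makes polylog many calls to fast procedures, and the prices are rationals of polylog length, so it is fast. If $\lambda<1$, the bound on the number of components may fail. We check this bound after each phase and stop if it fails, so the running time holds in all cases. ∎

## 7. Cut queries

We now prove Theorem 1(c). As in [Lee26], the oracle returns exact values and offline computation is free.

For disjoint sets $X,Y$, three queries determine $w(X,Y)$, because
$$2w(X,Y)=w(\partial X)+w(\partial Y)-w(\partial(X\cup Y)).$$
Queries can also be simulated after contracting vertices, scaling, or adding known weights.

A **row sum** is a quantity $\sum_{v'\ne v}w(v,v')g(v')$, where the vertex $v$ and the coefficients $g$ are known. If the coefficients are fixed-point numbers of polylog length, a row sum costs polylog queries: split the coefficients by sign and binary digit. If the weights and coefficients are polynomially bounded, rounding gives row sums with real coefficients to any inverse-polynomial accuracy at the same cost.

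In particular, **Lemma 3 costs $\tilde O(n)$ queries**. It uses the weights only to apply $P$ approximately and to evaluate level-set cuts inside clusters. Each of these polylog many operations needs $O(1)$ row sums per vertex.

### Step 1: Bring the weights into a polynomial range

Given a cut $X$, we can find an edge in it of weight at least $w(\partial X)/(4n^2)$ with $O(\log n)$ queries. To do so, repeatedly halve one side and then the other, always keeping the half with more crossing weight.

Grow $X$ from a single vertex, each time adding the outer endpoint of such an edge. If a cut of weight zero appears, return it. Otherwise let $\hat\lambda$ be the smallest value of $w(\partial X)$ seen for $X\ne V$. The edges found form a spanning tree with all weights at least $\hat\lambda/(4n^2)$. Hence
$$\lambda\le\hat\lambda\le4n^2\lambda.$$

While some vertex has degree above $4n^2\hat\lambda$, find an incident edge of weight above $\hat\lambda$ and contract it. This preserves all minimum cuts. So far we have used $O(n\log n)$ queries.

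Add the weight $\hat\lambda/(100n^4)$ to every pair of vertices. This raises each cut by at most $\lambda/100$. Try $O(\log n)$ scale factors $s$ covering the range from $1/\hat\lambda$ to $5n^2/\hat\lambda$, so that one of them has $1\le s\lambda\le5/4$.

For every guess, the scaled graph is complete and has weights between $n^{-O(1)}$ and $n^{O(1)}$. For the correct guess, every cut weighs at least 1, and every original minimum cut weighs at most $1.01\cdot5/4<4/3$. Steps 2 and 3 are run for each guess.

### Step 2: Reduce the total weight to $\tilde O(n)$

Let $W$ be the current total weight. Apply Lemma 3 with $k=2$, $\phi=1/16$ and $d(v)=\max\{1,\lceil2\deg_w(v)\rceil\}$, so that $d(V)\le n+4W$. In each core, merge all vertices of mass above $K$. By part 2 of the lemma, no cut of weight at most 2 separates two of them.

Each remaining edge either does not lie inside a core, or touches a vertex of mass at most $K$. So the new total weight is at most
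$$(n+4W)/16+nK/2\le W/4+nK.$$
After $O(\log n)$ repetitions the total weight is $\tilde O(n)$. If the graph collapses to one vertex, discard the guess. This cannot happen for the correct guess, where all original minimum cuts survive.

### Step 3: Simulate Theorem 2

Offline, we store all vertex states, the forests, the weights $h$, and the numbers $\rho_e$ and $x_e$ for *every* pair $e$. The weights $y_e=\rho_ew_e$ stay implicit.

Whether a pair is exposed, and its coefficient in each test, depend only on stored data. The same holds for the updates to $x_e$ and $\rho_e$ once $\chi$ and the sign in step (iii) have been chosen. The price computations of Section 6 use only $h$ and the forests.

Apart from step (i) of Lemma 8, the unknown weights enter only through:

* the $y$-degrees of vertices, blocks and components;
* Lemma 3, on graphs of blocks;
* the test values, $y(E')$, and $\sum_{e\in E'}y_e(1-x_e^2)$;
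* approximate values of $\Psi=\sum_ew_e\rho_e\ln(U/\rho_e)$.

These are computed in polylog many batches, each needing $O(1)$ row sums per vertex. The only coefficients that need rounding are the diffusion values and the logarithms in $\Psi$. The proofs above tolerate inverse-polynomial errors in both. The cost is $\tilde O(n)$ queries.

Step (i) must find all pairs with $y_e\ge u$. For each vertex $v$, search a balanced binary tree over the other vertices. Expand a node only if the $y$-weight between $v$ and that node's vertices is at least $u$. Over all $v$, this takes $O(n+y(E)\,u^{-1}\log n)$ row sums, and it reveals the weights of the pairs found. The proof of Lemma 8 shows that, at all times,
$$y(E)\le\Psi\le w(E)\ln U=\tilde O(n).$$
So this step also costs $\tilde O(n)$ queries.

Finally, apply Fact B to each output tree, using the original weights on the contracted graph. Every candidate is a cut of $G$. For the correct guess, Theorem 2 ensures that one of them is a minimum cut. Return the best candidate. ∎
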